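\documentclass[fleqn,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Sp}{{\mathbb S}^{n-1}}
\newcommand{\e}{\varepsilon}
\newcommand{\Ha}{\mathcal H^1}
\newcommand{\En}{\mathcal E}
\newcommand{\Lt}{\mathcal L}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{The sharp regularizing property of the eikonal equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $u$ be a locally Lipschitz solution of $|\nabla u|=1$ a.e.\ in an open subset of $\R^n$, $n\geq 2$.
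We prove that if $\nabla u$ has vanishing mean oscillation outside an arbitrary set of zero length, then $\nabla u$ is locally Lipschitz outside a locally finite set of conical points.
It follows that the assumption $\nabla u\in W^{s,p}$ has this regularizing effect exactly when $sp\geq n-1$.
In the plane this proves a conjecture of Ignat on $W^{1/p,p}$ solutions, which was known for $p\leq 3$.
The proof uses a kinetic formulation of order $n$, which extends the Jabin--Otto--Perthame regularity theorem to all dimensions.
We also show that, in the plane, the effect disappears for every $p>3$ if $W^{1/p,p}$ is enlarged to $B^{1/p}_{p,c_0}$.
\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$ be open, $n\geq 2$. By a weak solution of the eikonal equation we mean a locally Lipschitz function $u\colon\Omega\to\R$ such that
\begin{align}\label{eq:eik}
|\nabla u|=1\quad\text{a.e. in }\Omega\,.
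\end{align}
In the plane this is often written as $|m|=1$, $\dv m=0$ for $m=\nabla^\perp u$.
The simplest solutions are the affine functions of unit slope and the \emph{cones} $b\pm|x-a|$ with vertex $a$. We call these two kinds of functions \emph{models}.

Weak solutions can be very rough, but mild additional assumptions sometimes force a rigid structure.
Let us call a weak solution \emph{regular} if, for every open ball $D\subset\subset\Omega$, either $u$ coincides in $D$ with a cone whose vertex lies in $D$, or $u$ is differentiable in $D$ and
\begin{align}\label{eq:reg}
|u(y)-u(x)-\nabla u(x)\cdot(y-x)|\leq\frac{|y-x|^2}{2\dist(x,\partial D)}\qquad\forall x,y\in D\,.
\end{align}
The gradient of a regular solution is locally Lipschitz outside a locally finite set. Letting $D$ grow, one sees that a regular solution in $\R^n$ is a model.
Earlier work gives the following results.
\begin{itemize}
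\item If $u$ is differentiable and $|\nabla u|=1$ at every point, then $\nabla u$ is locally Lipschitz \cite{CC10,ignat24}.
Caffarelli and Crandall \cite{CC10} proved that if $\Omega=\R^n$ and this pointwise assumption holds outside a \emph{closed} $\Ha$-negligible set, then $u$ is a model.
\item For $n=2$, Jabin, Otto and Perthame \cite{JOP02} proved that zero-energy states of the Aviles--Giga functional \cite{AG87} are regular.
\item For $n=2$, Ignat \cite{ignat12} proved that $u$ is regular if $\nabla u\in W^{1/p,p}$ with $p\leq 2$, and conjectured that the restriction on $p$ is unnecessary (see \cite[Remark~2]{DLI15}).
De Lellis and Ignat \cite{DLI15} reached $p\leq 3$.
\item For $n=2$, Lamy, Lorent and Peng \cite{LLP25} proved that $u$ is regular if $\nabla u\in B^{1/3}_{6,\infty}$. They obtained exponents slightly below $6$ in a disk with boundary conditions and, following \cite{LP23}, conjectured that $B^{1/3}_{p,\infty}$ suffices for all $p>3$.
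\end{itemize}
The planar results all rely on the entropies of \cite{DKMO01}. These are specific to dimension two, and their productions are finite only when $\nabla u$ has one third of a derivative \cite{GL20}.

We give a necessary and sufficient condition for regularity which involves neither entropies nor fractional derivatives, and which is valid in every dimension.
A point $x\in\Omega$ is \emph{flat} if
\begin{align*}
\lim_{r\to 0}\ \frac 1r\ \min_{e\in\Sp}\ \max_{|z|\leq r}|u(x+z)-u(x)-e\cdot z|=0\,,
\end{align*}
and $S_u$ denotes the set of points which are not flat.
A point is flat if $u$ is differentiable there with $|\nabla u(x)|=1$.
By the Arzel\`a--Ascoli theorem, it is also flat if the mean oscillation of $\nabla u$ on $B_r(x)$ tends to zero with $r$.

\begin{thm}\label{t:main}
Let $n\geq 2$ and let $u$ be a weak solution of \eqref{eq:eik} in an open set $\Omega\subset\R^n$.
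If $\Ha(S_u)=0$, then $u$ is regular.
\end{thm}

Thus the singular set of an arbitrary weak solution is either locally finite or of positive length.
The main point is that $S_u$ is not assumed closed: a priori it could be dense, and $u$ need not be $C^1$ on any open set.
Exceptional sets of this kind are the ones that function spaces provide, and we obtain the complete range of the regularizing effect on the two scales above.

\begin{cor}\label{c:spaces}
Let $n\geq 2$ and $1\leq p<\infty$.
\begin{itemize}
\item[(i)] For $0<s\leq 1$, all weak solutions with $\nabla u\in W^{s,p}_\loc$ are regular if and only if $sp\geq n-1$.
\item[(ii)] For $0<s<1$, all weak solutions with $\nabla u\in B^s_{p,\infty,\loc}$ are regular if and only if $sp>n-1$.
\end{itemize}
\end{cor}

Here $f\in B^s_{p,\infty,\loc}$ means that $\|D^hf\|_{L^p(K)}=O(|h|^s)$ for compact $K\subset\Omega$, where $D^hf=f(\cdot+h)-f$.
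For $n=2$, part (i) proves Ignat's conjecture, and the case $s=1/3$ of part (ii) is the conjecture in \cite{LLP25}.
For $n=3$, part (i) shows for instance that $W^{2,2}$ solutions have only isolated conical singularities.

\begin{rem}
By the structure theorem of De Lellis and Otto \cite{DLO03}, the gradient of a planar solution with finite entropy productions has vanishing mean oscillation at $\Ha$-a.e.\ point outside its jump set.
Theorem~\ref{t:main} therefore applies whenever that jump set is $\Ha$-negligible. This covers the case of $L^p$ entropy productions considered in \cite{LP23,LLP26}.
In another direction, the condition $|e|=1$ cannot be dropped from the definition of flat points, in view of the everywhere differentiable solutions constructed in \cite{DM07}.
\end{rem}

The proof of Theorem~\ref{t:main} has two main ingredients. The first is a version of the regularity theorem of \cite{JOP02} in arbitrary dimension, for the energy
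\begin{align*}
\En(v;K)=\int_K\big|1-|\nabla v|^2\big|\,\big(1+|\nabla^2v|\big)^{n-1}\,dx\,.
\end{align*}

\begin{prop}\label{p:zero}
Let $u$ be a weak solution in $\Omega$. Assume that there are $v_k\in C^\infty(\Omega)$ such that $v_k\to u$ locally uniformly and $\En(v_k;K)\to 0$ for all compact $K\subset\Omega$. Then $u$ is regular.
\end{prop}

The second ingredient compares $u$ with the models. All balls $B=B_r(x)$ are closed, and we write $r(B)=r$ and $\lambda B=B_{\lambda r}(x)$.
A ball $B\subset\Omega$ is \emph{good} if $|u-\phi|\leq r(B)/12$ on $B$ for some model $\phi$, and \emph{bad} otherwise.
Given an at most countable family of balls $B_{r_i}(a_i)$, we define the \emph{weight} of a set $E$ by
\begin{align}\label{eq:weight}
W(E)=\sum\big\lbrace r_i\colon B_{r_i}(a_i)\cap E\neq\emptyset\big\rbrace\,.
\end{align}

\begin{prop}\label{p:descent}
There exists $\e=\e(n)>0$ with the following property. Let $u$ be a weak solution with $\Ha(S_u)=0$, and let $W$ be the weight of any family of balls.
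If $B$ is a bad ball with $20B\subset\Omega$ and $W(20B)\leq\e\,r(B)$, then there is a bad ball $B'$ such that
\begin{align*}
20B'\subset 20B\,,\qquad r(B')\leq r(B)/2\,,\qquad W(20B')\leq\e\,r(B')\,.
\end{align*}
\end{prop}

A simpler version of the same argument gives the following.

\begin{lem}\label{l:nobad}
Let $u$ be a weak solution with $\Ha(S_u)=0$. If all balls $B$ with $20B\subset\Omega$ are good, then $u$ is regular.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{t:main} from Proposition~\ref{p:descent} and Lemma~\ref{l:nobad}]
Suppose that there is a bad ball $B^0$ with $20B^0\subset\Omega$.
Cover $S_u$ by balls $B_{r_i}(a_i)$ with $r_i>0$ and $\sum r_i\leq\e\,r(B^0)$.
Proposition~\ref{p:descent} yields bad balls $B^j$ such that the balls $20B^j$ decrease to a point $x$ and $W(20B^j)\to 0$.
Then $W(\lbrace x\rbrace)=0$, so $x\notin S_u$.
Since $x$ is flat and $B^j\subset B_{21r(B^j)}(x)$, the ball $B^j$ is good for large $j$, a contradiction.
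Hence Lemma~\ref{l:nobad} applies.
\end{proof}

\subsection{The threshold on the critical Besov scale}

The commutator argument of \cite{DLI15} works one scale at a time. It uses the $W^{1/p,p}$ assumption only through the case $n=2$ of the condition
\begin{align}\label{eq:c0}
\int_K|D^h\nabla u|^p\,dx=o(|h|^{n-1})\quad\text{as }h\to 0\,,\qquad\text{for all compact }K\subset\Omega\,,
\end{align}
which in the plane means $\nabla u\in B^{1/p}_{p,c_0,\loc}$. This condition excludes jumps for every $p$.
Nevertheless, the restriction $p\leq 3$ cannot be removed from it.

\begin{thm}\label{t:c0}
\begin{itemize}
\item[(i)] A weak solution which satisfies \eqref{eq:c0} for some $1\leq p\leq n+1$ is regular.
\item[(ii)] There is a $\mathbb Z^2$-periodic, hence not regular, weak solution in $\R^2$ which satisfies \eqref{eq:c0} for all $p>3$.
\end{itemize}
\end{thm}

So $W^{1/p,p}$ and $B^{1/p}_{p,c_0}$ have the same effect on planar solutions exactly when $p\leq 3$.
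We do not decide the intermediate spaces $B^{1/p}_{p,q}$ with $3<p<q<\infty$, nor whether the exponent $n+1$ is optimal for $n\geq 3$.

\paragraph{Plan of the article.}
Proposition~\ref{p:zero} is proved in \S~\ref{s:zero}.
In \S~\ref{s:descent} we deduce Proposition~\ref{p:descent} and Lemma~\ref{l:nobad} from three lemmas, whose proofs occupy \S\S~\ref{s:straight}--\ref{s:scale}.
Corollary~\ref{c:spaces} is proved in \S~\ref{s:spaces} and Theorem~\ref{t:c0} in \S~\ref{s:c0}.

\paragraph{Notation.}
We write $A\lesssim B$ if $A\leq CB$ with $C$ depending only on $n$, and $B_r=B_r(0)$.
We fix a smooth even probability density $\rho$ supported in the open unit ball, and set $\rho_h=h^{-n}\rho(\cdot/h)$.
Matrices carry the operator norm. We often use that weak solutions are $1$-Lipschitz on convex subsets of $\Omega$, as well as the inequality
\begin{align}\label{eq:parab}
|re-z|\leq\frac{|re-z|^2+r^2}{2r}\leq r-e\cdot z+\frac{|z|^2}{2r}\qquad\text{for }r>0,\ |e|\leq 1,\ z\in\R^n\,.
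\end{align}

\section{Proof of Proposition~\ref{p:zero}}\label{s:zero}

The argument of \cite{JOP02} rests on the first order kinetic formulation of \cite{JP01}.
Its direct analogue in dimension $n\geq 3$ holds only for solutions whose level sets are spheres or hyperplanes \cite{BI17}.
We use instead an equation of order $n$. Let
\begin{align*}
\Lt=\partial_t+\xi\cdot\nabla_x\,,
\end{align*}
acting on functions of $(x,t,\xi)$. Our kinetic formulation is
\begin{align}\label{eq:kin}
\begin{aligned}
&\int_\Omega(\Lt^n\Phi)(x,u(x),\nabla u(x))\,dx=0\\
&\text{for all }\Phi\in C_c^\infty(\Omega\times\R\times\Sp)\text{ such that }\int_{\Sp}\Phi(x,t,\xi)\,d\xi\equiv 0\,.
\end{aligned}
\end{align}
For smooth solutions it reflects the fact that the area element of the level sets is a polynomial of degree at most $n-1$ along each characteristic.
The condition on the mean of $\Phi$ makes room for the cones.
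Proposition~\ref{p:zero} is the combination of the next two lemmas.

\begin{lem}\label{l:kin}
Under the assumptions of Proposition~\ref{p:zero}, $u$ satisfies \eqref{eq:kin}.
\end{lem}

\begin{lem}\label{l:rigid}
A weak solution which satisfies \eqref{eq:kin} is regular.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{l:kin}]
Fix $\Phi$ as in \eqref{eq:kin}, and let $K\subset\Omega$ be the projection of its support.
Let $\Psi(x,t,\cdot)$ be the solution with zero mean of $\Delta_{\Sp}\Psi=\Phi$.
Choose $\zeta\in C_c^\infty(0,\infty)$ equal to $1$ near $1$. We extend $\Phi$ to $\xi\in\R^n$, and define a vector field $V$, by
\begin{align*}
\Phi(x,t,r\xi)=\zeta(r)r^{-n}\Phi(x,t,\xi)\,,\qquad V(x,t,r\xi)=\zeta'(r)r^{2-n}\nabla_{\Sp}\Psi(x,t,\xi)\,,
\end{align*}
for $|\xi|=1$. Both are smooth and compactly supported, and in polar coordinates one finds
\begin{align}\label{eq:V}
\dv_\xi(\xi\Phi)=\dv_\xi V\,,\qquad V=0\ \text{ near }\lbrace|\xi|=1\rbrace\,.
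\end{align}

Let $v\in C^\infty(\Omega)$, $A=\nabla^2v$ and $H=(1-|\nabla v|^2)/2$, so that $\nabla H=-A\nabla v$.
Let $\sigma_j$ be the $j$-th elementary symmetric function of the eigenvalues of $A$, with $\sigma_0=1$.
The Newton tensors are defined by $T_{-1}=0$ and $T_j=\sigma_jI-AT_{j-1}$. They are symmetric, commute with $A$, and satisfy \cite{reilly73}
\begin{align*}
\dv T_j=0\,,\qquad\tr(AT_j)=(j+1)\sigma_{j+1}\,,\qquad AT_{n-1}=\sigma_nI\,.
\end{align*}
For a function $G(x,t,\xi)$ we write $[G]=G(x,v(x),\nabla v(x))$ and $\widetilde\nabla G=\nabla_xG+\xi\,\partial_tG$. Then $\nabla[G]=[\widetilde\nabla G]+A[\nabla_\xi G]$.
The symbol $\simeq$ will denote equality up to an error at most $C\En(v;K)$, with $C$ independent of $v$.

All functions of $(x,t,\xi)$ below are smooth, with compact support contained in $K\times\R\times\R^n$.
For any such vector field $X$,
\begin{align}\label{eq:ibp}
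\int[X]\cdot T_i\nabla H=-\int H\,T_i:\nabla[X]\simeq 0\qquad\text{if }i\leq n-2\,.
\end{align}
For $0\leq j\leq n-1$ we have $T_j\nabla v=\sigma_j\nabla v+T_{j-1}\nabla H$, and therefore
\begin{align*}
\dv\big([G]\,T_j\nabla v\big)
&=\sigma_j[\Lt G]+(j+1)\sigma_{j+1}[G]+[\nabla_\xi G]\cdot AT_j\nabla v\\
&\quad-2H\sigma_j[\partial_tG]+[\widetilde\nabla G]\cdot T_{j-1}\nabla H\,.
\end{align*}
We integrate over $\Omega$. By \eqref{eq:ibp}, the integral of the second line is $\simeq 0$.
If $j\leq n-2$, the same holds for the term $[\nabla_\xi G]\cdot AT_j\nabla v=-[\nabla_\xi G]\cdot T_j\nabla H$.
If $j=n-1$, that term equals $\sigma_n[\xi\cdot\nabla_\xi G]$. Hence
\begin{align*}
&\int\sigma_j[\Lt G]\simeq-(j+1)\int\sigma_{j+1}[G]\qquad\text{for }0\leq j\leq n-2\,,\\
&\int\sigma_{n-1}[\Lt G]\simeq-\int\sigma_n[\dv_\xi(\xi G)]\,.
\end{align*}
Applying these relations with $G=\Lt^{n-1-j}\Phi$ and using \eqref{eq:V}, we get
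\begin{align*}
\int[\Lt^n\Phi]\simeq(-1)^n(n-1)!\int\sigma_n[\dv_\xi V]\,.
\end{align*}
Now $\dv(T_{n-1}[V])=T_{n-1}:[\widetilde\nabla V]+\sigma_n[\dv_\xi V]$, and $|[\widetilde\nabla V]|\leq C|H|$ by \eqref{eq:V}. We conclude that
\begin{align*}
\Big|\int_\Omega(\Lt^n\Phi)(x,v,\nabla v)\,dx\Big|\leq C\,\En(v;K)\,.
\end{align*}
Take $v=v_k$. Since $|\nabla v_k|^2\to 1=|\nabla u|^2$ in $L^1_\loc$, the gradients $\nabla v_k$ converge to $\nabla u$ weakly, and then strongly, in $L^2_\loc$. Passing to the limit gives \eqref{eq:kin}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:rigid}]
Fix an open ball $D\subset\subset\Omega$. We label the characteristic $\lbrace(y+t\xi,t,\xi)\colon t\in\R\rbrace$ of $\Lt$ by $(y,\xi)\in\R^n\times\Sp$, and set
\begin{align*}
\pi(x,\xi)=(x-u(x)\xi,\xi)\,,\qquad\mathcal O=(\R^n\times\Sp)\setminus\pi(\partial D\times\Sp)\,.
\end{align*}
The open set $\mathcal O$ consists of the characteristics which miss the graph of $u$ over $\partial D$.
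Let $\lambda_0$ and $\lambda_1$ be the images of the measures $\mathbf 1_D\,dx$ and $u\mathbf 1_D\,dx$ under $x\mapsto\pi(x,\nabla u(x))$.

\medskip
\noindent\emph{Step 1. We have $\lambda_0(\mathcal O)=0$.}

Let $\varphi\in C_c^\infty(\mathcal O)$, and let $\tau(\xi)$ be a smooth tangent vector field on $\Sp$.
The function $\varphi(x-t\xi,\xi)$ vanishes for all $\xi$ when $(x,t)$ is in some neighborhood $N$ of the graph of $u$ over $\partial D$.
Choose $\chi\in C_c^\infty(\Omega\times\R)$ equal to $1$ near the graph over $\overline D$, and whose support meets the graph over $\Omega\setminus D$ only inside $N$. Then
\begin{align*}
\Phi=\chi(x,t)\,t^j\dv_{\Sp}\big(\tau(\xi)\,\varphi(x-t\xi,\xi)\big)
\end{align*}
is admissible in \eqref{eq:kin} and vanishes near the graph over $\Omega\setminus D$.
Near the graph over $\overline D$ it equals
\begin{align*}
t^j\dv_{\Sp}(\tau\varphi)-t^{j+1}\,\tau\cdot\nabla_y\varphi\,,
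\end{align*}
where the derivatives of $\varphi(y,\xi)$ are evaluated at $(x-t\xi,\xi)$.
Since $\Lt$ annihilates functions of $(x-t\xi,\xi)$, the choices $j=n-1$ and $j=n$ give
\begin{align}\label{eq:moments}
\int\tau\cdot\nabla_y\varphi\,d\lambda_0=0\,,\qquad
\int\dv_{\Sp}(\tau\varphi)\,d\lambda_0=(n+1)\int\tau\cdot\nabla_y\varphi\,d\lambda_1\,.
\end{align}

Near a given point of $\mathcal O$, choose a smooth orthonormal frame $\tau_1(\xi),\ldots,\tau_{n-1}(\xi)$ of $\xi^\perp$.
We use the coordinates $z_i=y\cdot\tau_i(\xi)$, $c=y\cdot\xi$ and $\xi$, on a neighborhood which is the product of a ball in $z$ and an open set in $(c,\xi)$.
The first identity in \eqref{eq:moments} says that $\nabla_z\lambda_0=0$. Hence $\lambda_0=dz\otimes\nu$ there, for some measure $\nu$ in the variables $(c,\xi)$.

In the second identity take $\tau=\tau_i$ and $\varphi=\eta(z)g(c,\xi)$. At fixed $y$ we have $\tau_i\cdot\nabla_\xi c=z_i$, so
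\begin{align*}
\bigg|\Big(\int\eta\,dz\Big)\int\tau_i\cdot\nabla_\xi g\,d\nu+\Big(\int z_i\eta\,dz\Big)\int\partial_cg\,d\nu\bigg|\leq C\sup|g|\,,
\end{align*}
with $C$ independent of $g$.
The two moments of $\eta$ can be prescribed to be $(1,0)$ or $(0,1)$. Thus all first derivatives of $\nu$ are measures, and $\nu$ is a $BV_\loc$ function.
This shows that $\lambda_0$ is absolutely continuous in $\mathcal O$.

On the other hand, $\lambda_0$ is concentrated on the image under $\pi$ of the graph of $\nabla u$.
By Fubini's theorem this graph is negligible in $D\times\Sp$. As $\pi$ is a Lipschitz map between manifolds of the same dimension, the image is negligible too.
Hence $\lambda_0(\mathcal O)=0$.

\medskip
\noindent\emph{Step 2. The conical case.}

Let $\Gamma\subset D\times\Sp$ be the support of the image of $\mathbf 1_D\,dx$ under $x\mapsto(x,\nabla u(x))$. It projects onto $D$.
By Step~1, $\Gamma$ does not meet the open set $\pi^{-1}(\mathcal O)$. This means that for every $(x,\xi)\in\Gamma$ there is $s\neq 0$ such that
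\begin{align}\label{eq:halfray}
x+s\xi\in\partial D\,,\qquad u(x+s\xi)=u(x)+s\,.
\end{align}
Being $1$-Lipschitz, $u$ is then affine on $[x,x+s\xi]$.

Suppose that $\lbrace a\rbrace\times\Sp\subset\Gamma$ for some $a\in D$.
Let $\Xi^\pm$ be the set of directions $\xi$ for which \eqref{eq:halfray} holds at $x=a$ with $\pm s>0$. These two sets cover $\Sp$.
If $\xi\in\Xi^+$ and $\xi'\in\Xi^-$, then $2s=u(a+s\xi)-u(a-s\xi')\leq s|\xi+\xi'|$ for small $s>0$, so $\xi=\xi'$.
Since $\Sp$ is not a single point, one of the two sets is empty. Therefore $u=u(a)\pm|\cdot-a|$ in $D$.

\medskip
\noindent\emph{Step 3. The remaining case.}

Now each point of $D$ has a neighborhood $U$ in which $\nabla u$ a.e.\ avoids some nonempty open subset of $\Sp$.
Let $b(\xi)$ be smooth, supported in that subset, with integral $1$.
For $\Phi$ supported over $U$, subtracting $b(\xi)\int_{\Sp}\Phi$ from $\Phi$ does not change the integral in \eqref{eq:kin}.
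Using a partition of unity, we see that this integral vanishes for all $\Phi\in C_c^\infty(D\times\R\times\Sp)$.
In other words, the image $F$ of $\mathbf 1_D\,dx$ under $x\mapsto(x,u(x),\nabla u(x))$ satisfies $\Lt^nF=0$ in $D\times\R\times\Sp$.

In the coordinates $(y,t,\xi)$, $y=x-t\xi$, this reads $\partial_t^nF=0$.
So, near any compact piece of a characteristic lying over $D$, the measure $F$ is a polynomial in $t$ whose coefficients are distributions in $(y,\xi)$.
If it vanishes near one point of that piece, it vanishes near all of them.

Given $x\in D$, choose $\xi$ with $(x,\xi)\in\Gamma$. Then $(x,u(x),\xi)$ is in the support of $F$, hence so is $(x+s\xi,u(x)+s,\xi)$ as long as $x+s\xi\in D$.
This forces $u(x+s\xi)=u(x)+s$. In particular $u(x\pm r\xi)=u(x)\pm r$ for $r=\dist(x,\partial D)$, and thus
\begin{align*}
r-|r\xi-z|\leq u(x+z)-u(x)\leq|r\xi+z|-r\qquad\text{whenever }x+z\in D\,.
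\end{align*}
By \eqref{eq:parab}, $u$ is differentiable at $x$ with gradient $\xi$, and \eqref{eq:reg} holds.
\end{proof}

\section{Proof of Proposition~\ref{p:descent} and Lemma~\ref{l:nobad}}\label{s:descent}

As in \cite{LLP25}, we work with approximate characteristics, along which $u$ varies with almost unit speed.
Given $\omega\geq 0$, we say that a ball $B\subset\Omega$ is \emph{$\omega$-straight} if one of the following holds.
\begin{itemize}
\item[(A)] For every ball $B_r(y)\subset B$,
\begin{align*}
\max_{B_r(y)}u\geq u(y)+r-\omega\qquad\text{and}\qquad\min_{B_r(y)}u\leq u(y)-r+\omega\,.
\end{align*}
\item[(B)] There is a cone $\phi$ such that $|u-\phi|\leq\omega$ on $B$.
\end{itemize}
This property persists when $\omega$ increases, and every ball $B\subset\Omega$ is $r(B)$-straight.
The first lemma bounds $\omega$ linearly by the size of the bad balls.

\begin{lem}\label{l:straight}
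Let $u$ be a weak solution with $\Ha(S_u)=0$, and let $B_{7L}(x)\subset\Omega$.
Assume that the union of the bad balls contained in $B_{7L}(x)$ can be covered by balls whose diameters have sum at most $\omega$.
Then $B_L(x)$ is $\omega$-straight.
\end{lem}

The second lemma produces smooth approximations at a variable scale.
Let $U$ be an open ball and let $d\colon\R^n\to(0,\infty)$ be $1$-Lipschitz. Set
\begin{align*}
L(x)=d(x)/1000\,,\qquad\ell(x)=L(x)/100\,.
\end{align*}
A \emph{$d$-net} of $U$ is a maximal family of points $x_\alpha\in\overline U$ such that the balls $B_{\ell(x_\alpha)/5}(x_\alpha)$ are disjoint.
It is finite, and the balls $B_{\ell(x_\alpha)/2}(x_\alpha)$ cover $\overline U$. We write $d_\alpha$, $L_\alpha$, $\ell_\alpha$ for the values at $x_\alpha$.

\begin{lem}\label{l:glue}
Let $u$ be a weak solution and $(x_\alpha)$ a $d$-net of $U$, with $d\leq 1$.
Assume that each $B_{L_\alpha}(x_\alpha)$ is contained in $\Omega$ and is $\omega_\alpha$-straight, with $0<\omega_\alpha\leq L_\alpha$.
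Then there is $v\in C^\infty(U)$ such that
\begin{align*}
\sup_U|v-u|\lesssim\sup d\,,\qquad\En(v;U)\lesssim\sum_\alpha\omega_\alpha\,.
\end{align*}
\end{lem}

In the proof of Proposition~\ref{p:descent}, we will have two bounds on $\omega_\alpha$. One is the radius $L_\alpha$. The other is $\e^{-1}$ times a weight whose total is $\e$.
Neither is small after summation. The third lemma chooses the scale so that their minimum is.

\begin{lem}\label{l:scale}
Let $W$ be as in \eqref{eq:weight}, with $\sum r_i\leq\e<1$. There is a $1$-Lipschitz function $d$ with $0<d\lesssim\e$ such that every $d$-net satisfies
\begin{align*}
\sum_\alpha\min\Big\lbrace d_\alpha\,,\ \frac 1\e W\big(B_{d_\alpha/5}(x_\alpha)\big)\Big\rbrace\lesssim\e^{1/n}\,.
\end{align*}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{l:nobad} from Lemmas~\ref{l:straight} and \ref{l:glue}]
Let $U\subset\subset\Omega$ be an open ball, and let $d$ be a small constant.
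By Lemma~\ref{l:straight} the balls $B_{L}(x_\alpha)$ are $0$-straight, so we may apply Lemma~\ref{l:glue} with $\omega_\alpha=L^{n+1}$.
As $d\to 0$ we get $v\to u$ uniformly in $U$ and $\En(v;U)\to 0$. By Proposition~\ref{p:zero}, $u$ is regular in every such $U$, hence in $\Omega$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:descent} from Lemmas~\ref{l:straight}--\ref{l:scale}]
Suppose that the statement fails along a sequence $\e_k\to 0$, for solutions $u_k$ and weights $W_k$.
We rescale so that $B=B_1$ and $u_k(0)=0$, and we discard the balls of the family which do not meet $B_{20}$.
Then $B_1$ is bad for $u_k$, the radii of the $k$-th family satisfy $\sum r_i\leq\e_k$, and
\begin{align}\label{eq:heavy}
W_k(20B')>\e_k\,r(B')\qquad\text{for all bad }B'\text{ with }20B'\subset B_{20},\ r(B')\leq 1/2\,.
\end{align}
Along a subsequence, $u_k$ converges uniformly on $B_{20}$ to a $1$-Lipschitz function $u$. Let $U$ be the interior of $B_{13}$.

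\medskip
\noindent\emph{Step 1. There is $C_0=C_0(n)$ such that, for $x\in B_{13}$ and $L\leq 1/20$, the ball $B_L(x)$ is $\omega_k(x,L)$-straight for $u_k$, where}
\begin{align*}
\omega_k(x,L)=\frac{C_0}{\e_k}W_k(B_{140L}(x))\,.
\end{align*}

Let $B'\subset B_{7L}(x)$ be bad. Then $20B'\subset B_{140L}(x)\subset B_{20}$, and \eqref{eq:heavy} applies.
If $20B'$ meets a ball $B_{r_i}(a_i)$ with $r_i\geq r(B')$, then $B'\subset B_{22r_i}(a_i)$.
The bad balls of this kind are thus covered with total diameter at most $44\,W_k(B_{140L}(x))$.

For any other bad ball $B'$, all the $B_{r_i}(a_i)$ which meet $20B'$ have their centers in $21B'$.
By Vitali's lemma, these other bad balls are covered by the balls $105B'_j$, for a subfamily such that the $21B'_j$ are disjoint.
No index $i$ contributes to two of the weights $W_k(20B'_j)$, so \eqref{eq:heavy} gives $\e_k\sum_jr(B'_j)\leq W_k(B_{140L}(x))$.
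The claim follows from Lemma~\ref{l:straight}.

\medskip
\noindent\emph{Step 2. The limit $u$ is a weak solution in $U$.}

Both (A) and (B) imply that
\begin{align*}
\max_{B_L(x)}|u_k-u_k(x)|\geq L-2\omega_k(x,L)\,.
\end{align*}
For fixed $L$ and large $k$, all $r_i$ are at most $L$, and then $\int_U\omega_k(x,L)\,dx\lesssim L^n$. Letting $k\to\infty$ we find
\begin{align*}
\int_U\Big(1-\frac 1L\max_{B_L(x)}|u-u(x)|\Big)\,dx\lesssim L^{n-1}\,.
\end{align*}
Letting $L\to 0$ gives $\int_U(1-|\nabla u|)\,dx\leq 0$, so $|\nabla u|=1$ a.e.\ in $U$.

\medskip
\noindent\emph{Step 3. Conclusion.}

For large $k$, let $d$ be the function given by Lemma~\ref{l:scale} for $W_k$ and $\e_k$, and choose a $d$-net of $U$.
By Step~1 we can apply Lemma~\ref{l:glue} to $u_k$ with
\begin{align*}
\omega_\alpha=\min\big\lbrace L_\alpha\,,\ \omega_k(x_\alpha,L_\alpha)+\e_kL_\alpha^n\big\rbrace\,.
\end{align*}
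Since $140L_\alpha\leq d_\alpha/5$ and $\sum L_\alpha^n\lesssim 1$, we obtain $v_k\in C^\infty(U)$ with
\begin{align*}
\sup_U|v_k-u_k|\lesssim\e_k\,,\qquad\En(v_k;U)\lesssim\e_k^{1/n}\,.
\end{align*}
By Proposition~\ref{p:zero}, $u$ is regular in $U$.
Taking for $D$ the interior of $B_{12}$, we see that $|u-\phi|\leq 1/24$ on $B_1$ for some model $\phi$.
Hence $B_1$ is good for $u_k$ when $k$ is large, a contradiction.
\end{proof}

\section{Proof of Lemma~\ref{l:straight}}\label{s:straight}

We follow the maximum of $u$ over growing balls, using that almost every sphere avoids $S_u$. For related uses of $\Ha$-negligible exceptional sets, see \cite{buczolich92,CC10}.
The maximum can lose speed only at local maxima of $u$. The next lemma relates these to bad balls.

\begin{lem}\label{l:peak}
Let $0<t\leq R$ and $B_R(z)\subset\Omega$. Assume that $u\leq u(z)$ on $B_t(z)$, and that the balls $B_s(z)$ are good for all $s\in[t,R]$. Then
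\begin{align*}
u(y)\leq u(z)-\tfrac 12|y-z|\qquad\text{for }t\leq|y-z|\leq R\,.
\end{align*}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{l:straight} from Lemma~\ref{l:peak}]
Let $y\in B_L(x)$ and $0<r_0\leq 2L$. The function $M(r)=\max_{B_r(y)}u$ is nondecreasing and $1$-Lipschitz on $[0,r_0]$.
For a.e.\ $r\in(0,r_0)$ it is differentiable at $r$, and $\partial B_r(y)\cap S_u=\emptyset$.
If, for such $r$, the maximum is attained at a point of $\partial B_r(y)$, then the flatness of that point gives $M(r+s)\geq M(r)+s-o(s)$ as $s\downarrow 0$. So $M'(r)=1$.
Otherwise the maximum is attained at an interior point $z$, and
\begin{align}\label{eq:stuck}
u\leq u(z)\ \text{ on }B_t(z)\,,\qquad\text{where }t=r-|z-y|>0\,.
\end{align}
The ball $B_t(z)$ touches $\partial B_r(y)$.
Suppose that every ball $B_t(z)$ arising in this way lies in a bad ball contained in $B_{7L}(x)$.
Then the radii of the second kind have measure at most $\omega$, and
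\begin{align}\label{eq:gain}
M(r_0)\geq u(y)+r_0-\omega\,.
\end{align}
We check this supposition in two situations.

Assume first that no point $a\in B_L(x)$ maximizes or minimizes $u$ over $B_{4L}(a)$. Let $B_{r_0}(y)\subset B_L(x)$.
In \eqref{eq:stuck} we then have $z\in B_L(x)$ and $t\leq L$.
By Lemma~\ref{l:peak}, one of the balls $B_s(z)$, $t\leq s\leq 4L$, is bad.
So \eqref{eq:gain} holds. The same applies to $-u$, and this proves (A).

Otherwise, after replacing $u$ by $-u$ if necessary, some $a\in B_L(x)$ maximizes $u$ over $B_{4L}(a)$.
Let $y\in B_L(x)\setminus\lbrace a\rbrace$ and $r_0=|y-a|$.
In \eqref{eq:stuck} we now have
\begin{align*}
z\in B_{3L}(x)\,,\qquad t<|z-a|\leq 4L\,,\qquad u(a)\geq u(z)\,.
\end{align*}
By Lemma~\ref{l:peak} with $R=|z-a|$, one of the balls $B_s(z)\subset B_{7L}(x)$, $t\leq s\leq R$, is bad.
So \eqref{eq:gain} holds again. Since $M(r_0)=u(a)$, we get
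\begin{align*}
u(a)-|y-a|\leq u(y)\leq u(a)-|y-a|+\omega\,,
\end{align*}
which proves (B).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:peak}]
Let $s\in[t,R]$ be such that $u\leq u(z)$ on $B_s(z)$, and let $\phi$ be a model with $|u-\phi|\leq s/12$ on $B_s(z)$.
Then $\phi\leq\phi(z)+s/6$ on $B_s(z)$. This is possible only if $\phi=b-|\cdot-a|$ with $|a-z|\leq s/6$. For $y\in\partial B_s(z)$ it follows that
\begin{align*}
u(y)-u(z)\leq-|y-a|+|z-a|+\frac s6\leq-\frac s2\,.
\end{align*}
As $u$ is $1$-Lipschitz, the inequality $u\leq u(z)$ extends to the ball of radius $\min(3s/2,R)$.
Starting from $s=t$, we reach the radius $R$ in finitely many steps. The displayed estimate then holds for all $s\in[t,R]$.
\end{proof}

\section{Proof of Lemma~\ref{l:glue}}\label{s:glue}

We glue local approximations. In case (B) they are smoothed cones, and in case (A) they are given by the next lemma.

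\begin{lem}\label{l:local}
If (A) holds on $B_L(x)$ with $0<\omega\leq L$, there is a smooth function $v$ on $B_{L/4}(x)$ such that
\begin{align*}
|v-u|\lesssim\omega\,,\quad|\nabla v|\leq 1\,,\quad|\nabla^2v|\lesssim\frac 1L\,,\quad\int_{B_{L/4}(x)}(1-|\nabla v|^2)\lesssim\omega L^{n-1}\,.
\end{align*}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{l:glue} from Lemma~\ref{l:local}]
If $B_{L_\alpha}(x_\alpha)$ satisfies (A), let $v_\alpha$ be given by Lemma~\ref{l:local}.
Otherwise it satisfies (B) with a cone $b_\alpha\pm|\cdot-a_\alpha|$. We then call $\alpha$ \emph{conical} and set
\begin{align*}
v_\alpha(y)=b_\alpha\pm\sqrt{|y-a_\alpha|^2+\omega_\alpha^2}\,.
\end{align*}
In this case $|v_\alpha-u|\leq 2\omega_\alpha$ on $B_{L_\alpha}(x_\alpha)$, and
\begin{align}\label{eq:cone}
1-|\nabla v_\alpha|^2=\frac{\omega_\alpha^2}{|y-a_\alpha|^2+\omega_\alpha^2}\,,\qquad|\nabla^2v_\alpha|\leq\frac 1{|y-a_\alpha|}\,.
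\end{align}
Let $B^\alpha=B_{\ell_\alpha}(x_\alpha)$. These balls have bounded overlap, and the balls $\frac 12B^\alpha$ cover $U$.
Choose a smooth partition of unity $(\chi_\alpha)$ on $U$, with $\chi_\alpha\geq 0$ supported in $B^\alpha$ and $|\nabla^j\chi_\alpha|\lesssim\ell_\alpha^{-j}$ for $j=1,2$.
Set $v=\sum\chi_\alpha v_\alpha$. The bound on $|v-u|$ is clear.

Fix $\alpha$ and write $\ell=\ell_\alpha$. In the rest of the proof, $\beta$ and $\gamma$ range over the indices whose balls meet $B^\alpha$.
There are boundedly many of them. They satisfy $\ell/2\leq\ell_\beta\leq 2\ell$ and $4B^\alpha\subset B_{L_\beta/4}(x_\beta)$.
Let $\omega=\max_\beta\omega_\beta$, so that $\omega\lesssim\ell$. It suffices to prove that
\begin{align}\label{eq:cell}
\En(v;B^\alpha\cap U)\lesssim\omega\,.
\end{align}
On $4B^\alpha$ we have $|v_\beta-v_\gamma|\lesssim\omega$. Hence $|\nabla v-\sum\chi_\beta\nabla v_\beta|\lesssim\omega/\ell$ on $B^\alpha\cap U$, and there
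\begin{align}
\big|1-|\nabla v|^2\big|&\lesssim\frac\omega\ell+\sum_\beta(1-|\nabla v_\beta|^2)+\sum_{\beta,\gamma}|\nabla v_\beta-\nabla v_\gamma|^2\,,\label{eq:defect}\\
1+|\nabla^2v|&\lesssim\frac 1\ell+\sum_{\beta\text{ conical}}\frac 1{|y-a_\beta|}\,.\label{eq:hess}
\end{align}
In particular $|\nabla v|\lesssim 1$ and
\begin{align}\label{eq:hessint}
\int_{B^\alpha\cap U}(1+|\nabla^2v|)^{n-1}\lesssim\ell\,.
\end{align}

Assume first that no conical $\beta$ has its vertex in $3B^\alpha$. Then $|\nabla^2v_\beta|\lesssim 1/\ell$ on $2B^\alpha$ for all $\beta$.
Interpolating between this bound and $|v_\beta-v_\gamma|\lesssim\omega$ gives $|\nabla v_\beta-\nabla v_\gamma|^2\lesssim\omega/\ell$ on $B^\alpha$.
By Lemma~\ref{l:local} and \eqref{eq:cone}, the right-hand side of \eqref{eq:defect} has integral $\lesssim\omega\ell^{n-1}$ over $B^\alpha$.
The right-hand side of \eqref{eq:hess} is $\lesssim 1/\ell$, and \eqref{eq:cell} follows.

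Assume now that one of the cones, say $b+|\cdot-a|$, has its vertex in $3B^\alpha$. The other sign is treated in the same way.
By \eqref{eq:hessint} we may assume $\omega\leq c\ell$, for a small constant $c=c(n)$.
On $B_\ell(a)\subset 4B^\alpha$, every $v_\beta$ is within $C_1\omega$ of this cone, with $C_1=C_1(n)$. For $s=4C_1\omega\leq\ell$ and a unit vector $e$, we get
\begin{align*}
v_\beta(a+se)+v_\beta(a-se)-2v_\beta(a)\geq s\,.
\end{align*}
So $\partial_e^2v_\beta\geq 1/s$ at some point of $B_s(a)$. If $c$ is small, this contradicts the Hessian bound in Lemma~\ref{l:local}.
Hence every $\beta$ is conical, with the sign $+$, and $|a_\beta-a|\leq 2s$ by \eqref{eq:cone}.
Now \eqref{eq:defect} gives
\begin{align*}
\big|1-|\nabla v|^2\big|\lesssim\frac\omega\ell+\frac{\omega^2}{(\omega+|y-a|)^2}\,.
\end{align*}
By \eqref{eq:hessint}, the first term contributes $\lesssim\omega$ to the energy.
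For the second, note that $\omega+|y-a|$ is comparable to $\omega+|y-a_\beta|$, and that $1/\ell\lesssim 1/|y-a_\beta|$ on $B^\alpha$.
By \eqref{eq:hess}, its contribution is at most a constant times
\begin{align*}
\int_{\R^n}\frac{\omega^2}{(\omega+|y|)^2}\frac{dy}{|y|^{n-1}}\lesssim\omega\,.
\end{align*}
This proves \eqref{eq:cell}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:local}]
Take $x=0$, and set $h=\sqrt{\omega L}/2$ and $v=u*\rho_h$ on $B_{L/2}$. Then $|\nabla v|\leq 1$.

Let $y\in B_{L/2}$ and $r=L/2$. Let $y+re^+$ and $y-re^-$ be a maximum point and a minimum point of $u$ on $B_r(y)$.
By (A), the Lipschitz bound and \eqref{eq:parab},
\begin{align*}
e^+\cdot z-2\omega\leq u(y+z)-u(y)\leq e^-\cdot z+2\omega\qquad\text{for }|z|\leq h\,.
\end{align*}
Applying this to $\pm z$ gives $|(e^+-e^-)\cdot z|\leq 4\omega$. So $u$ is within $6\omega$ of an affine function on $B_h(y)$.
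Consequently $|v-u|\lesssim\omega$ and $|\nabla^2v|\lesssim\omega/h^2\lesssim 1/L$ on $B_{L/2}$.

For the integral bound we compare $v$ with an exact solution,
\begin{align*}
w(y)=\max_{|y'|=L/3}\big(u(y')-|y-y'|\big)\,,\qquad y\in B_{L/3}\,.
\end{align*}
We have $w\leq u$ and $|\nabla w|=1$ a.e. We claim that $w\geq u-2\omega$.
Given $y\in B_{L/3}$, let $r=2L/3$. By (A), a maximum point of $u$ on $B_r(y)$ lies within distance $\omega$ of $\partial B_r(y)$.
Hence $u(y'')\geq u(y)+r-2\omega$ for some $y''\in\partial B_r(y)$.
The segment $[y,y'']$ contains a point $y'$ with $|y'|=L/3$, and
\begin{align*}
u(y')\geq u(y'')-(r-|y'-y|)\geq u(y)+|y'-y|-2\omega\,.
\end{align*}
This proves the claim.

Let $\chi$ be a smooth cutoff with $\mathbf 1_{B_{L/4}}\leq\chi\leq\mathbf 1_{B_{3L/10}}$ and $|\nabla\chi|\lesssim 1/L$.
Near $B_{3L/10}$ we have $\nabla^2w\geq-CI/L$ in the sense of distributions, since each of the cones defining $w$ satisfies this bound.
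Thus $\Delta w$ is a measure there, and
\begin{align*}
\int\chi\,|\Delta w|\leq\int\chi\,\Delta w+CL^{n-1}\lesssim L^{n-1}\,.
\end{align*}
Since $|w-v|\lesssim\omega$, we conclude that
\begin{align*}
\int\chi\,(1-|\nabla v|^2)&=\int\chi\,\nabla(w-v)\cdot\nabla(w+v)\\
&=-\int(w-v)\,\dv\big(\chi\nabla(w+v)\big)\lesssim\omega L^{n-1}\,.\qedhere
\end{align*}
\end{proof}

\section{Proof of Lemma~\ref{l:scale}}\label{s:scale}

We enlarge the balls by independent exponential random factors. This device comes from the theory of low-diameter decompositions of metric spaces and graphs \cite{bartal96,MPX13}.

\begin{proof}[Proof of Lemma~\ref{l:scale}]
Let $\kappa=\e^{1/n}$. Choose $\delta\in(0,\e]$ so small that $\sum_{r_i\leq\delta}r_i\leq\e^2$, and let $J$ be the finite set of indices with $r_j>\delta$.
Let $X_j$, $j\in J$, be independent exponential random variables of mean $1$. Set $R_j=(10+X_j)r_j$ and
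\begin{align*}
d(x)=\max\Big\lbrace 10\delta\,,\ \max_{j\in J}\big(R_j-|x-a_j|\big)\Big\rbrace\,.
\end{align*}
This function is positive and $1$-Lipschitz, and $d(a_i)\geq 10r_i$ for all $i$.
If $i\in J$, then $d(a_i)=R_j-|a_i-a_j|$ for some $j\in J$. We call $i\in J$ \emph{exposed} if, for one such $j$, we have $d(a_i)<\kappa r_j$.

Each $i\in J$ is exposed with probability at most $\kappa$. Indeed, let $Y_j=R_j-|a_i-a_j|$, and let $M_j$ be the maximum of $0$ and of the $Y_k$ with $k\neq j$.
If $i$ is exposed, then $M_j\leq Y_j<M_j+\kappa r_j$ for some $j$.
For any number $M$, the density of $Y_j$ on $[M,\infty)$ is at most $\mathbb P(Y_j\geq M)/r_j$. As $Y_j$ and $M_j$ are independent,
\begin{align*}
\mathbb P(i\text{ is exposed})\leq\sum_{j\in J}\mathbb P(M_j\leq Y_j<M_j+\kappa r_j)\leq\kappa\sum_{j\in J}\mathbb P(Y_j\geq M_j)\leq\kappa\,.
\end{align*}
The last inequality holds because the events $\lbrace Y_j\geq M_j\rbrace$ are almost surely disjoint.
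Consequently the random variable
\begin{align*}
Z=\frac 1\e\sum_{i\text{ exposed}}r_i+\sum_{j\in J}\frac{R_j^n}{(\kappa r_j)^{n-1}}
\end{align*}
has expectation $\lesssim\kappa+\kappa^{1-n}\e=2\kappa$. We fix a realization with $Z\lesssim\kappa$.
Then $\sum R_j\leq\kappa^{n-1}Z\lesssim\e$, so $d\lesssim\e$.

Let $(x_\alpha)$ be a $d$-net. Say that $\alpha$ \emph{sees} $i$ if $B_{r_i}(a_i)$ meets $B_{d_\alpha/5}(x_\alpha)$.
In that case $10r_i\leq d(a_i)\leq\frac 65d_\alpha+r_i$, and therefore
\begin{align}\label{eq:sees}
|x_\alpha-a_i|\leq\tfrac 13d_\alpha\,,\qquad\tfrac 23d_\alpha\leq d(a_i)\leq\tfrac 43d_\alpha\,.
\end{align}
By the disjointness in the definition of a net, each $i$ is seen by boundedly many $\alpha$.
Consider first those $\alpha$ which see only exposed indices and indices outside $J$. Their total contribution to the sum in the lemma is
\begin{align*}
\lesssim\frac 1\e\Big(\sum_{i\text{ exposed}}r_i+\e^2\Big)\leq Z+\e\,.
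\end{align*}
Any other $\alpha$ sees some $i\in J$ such that $\kappa r_j\leq d(a_i)=R_j-|a_i-a_j|$ for some $j\in J$. By \eqref{eq:sees},
\begin{align*}
\tfrac 34\kappa r_j\leq d_\alpha\leq\tfrac 32R_j\,,\qquad|x_\alpha-a_j|\leq\tfrac 32R_j\,.
\end{align*}
For a given $j$, comparing volumes shows that the indices $\alpha$ with these properties satisfy
\begin{align*}
\sum d_\alpha\lesssim(\kappa r_j)^{1-n}\sum d_\alpha^n\lesssim(\kappa r_j)^{1-n}R_j^n\,.
\end{align*}
Summing over $j$, their total contribution is $\lesssim Z$. Since $Z+\e\lesssim\kappa$, the lemma is proved.
\end{proof}

\section{Proof of Corollary~\ref{c:spaces}}\label{s:spaces}

\begin{proof}[Proof of Corollary~\ref{c:spaces}]
Let $\nabla u\in W^{s,p}_\loc$ with $sp\geq n-1$, and let $U\subset\subset\Omega$ be an open ball.
Define $g\in L^1(U)$ by $g=|\nabla^2u|^p$ if $s=1$, and by
\begin{align*}
g(y)=\int_U\frac{|\nabla u(y)-\nabla u(z)|^p}{|y-z|^{n+sp}}\,dz
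\end{align*}
if $s<1$. For $B_r(x)\subset U$ and $r\leq 1$ we have, using Poincar\'e's inequality if $s=1$,
\begin{align*}
\fint_{B_r(x)}\fint_{B_r(x)}|\nabla u(y)-\nabla u(z)|^p\,dy\,dz\leq Cr^{sp-n}\int_{B_r(x)}g\leq\frac Cr\int_{B_r(x)}g\,.
\end{align*}
For any integrable $g$ and $n\geq 2$, the last expression tends to zero with $r$ at $\Ha$-a.e.\ $x$ \cite[\S~2.4.3]{EG92}.
So $\Ha(S_u)=0$, and $u$ is regular by Theorem~\ref{t:main}.
Sufficiency in (ii) follows, because $B^s_{p,\infty,\loc}\subset W^{s',p}_\loc$ for $s'<s$.

For necessity, write $x=(x',x_n)$. The solution $u(x)=|x'|$ is singular along a line, so it is not regular.
It satisfies $|D^h\nabla u|\lesssim\min(1,|h|/|x'|)$. Hence, locally, $\int|D^h\nabla u|^p$ is $O(|h|^{\min(p,n-1)})$, with an additional logarithmic factor if $p=n-1$.
For $s<1$ this gives $\nabla u\in W^{s,p}_\loc$ if $sp<n-1$, and $\nabla u\in B^s_{p,\infty,\loc}$ if $sp\leq n-1$.
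Finally, $\nabla u\in W^{1,p}_\loc$ if $p<n-1$.
\end{proof}

\section{Proof of Theorem~\ref{t:c0}}\label{s:c0}

\begin{proof}[Proof of Theorem~\ref{t:c0}(i)]
Since $\nabla u$ is bounded, we may assume $p=n+1$. Work in an open ball $U\subset\subset\Omega$, and set
\begin{align*}
v_\delta=u*\rho_\delta\,,\qquad g_\delta(x)=\fint_{B_\delta}|D^h\nabla u(x)|^{n+1}\,dh\,.
\end{align*}
As in \cite{DLI15}, we note that $1-|\nabla v_\delta(x)|^2$ is the variance of $\nabla u$ with respect to $\rho_\delta(x-\cdot)$, and that $\nabla\rho_\delta$ has zero integral. Therefore
\begin{align*}
0\leq 1-|\nabla v_\delta|^2\lesssim g_\delta^{\frac 2{n+1}}\,,\qquad|\nabla^2v_\delta|\lesssim\delta^{-1}g_\delta^{\frac 1{n+1}}\,.
\end{align*}
Since $\int_Ug_\delta=o(\delta^{n-1})$, we get $\En(v_\delta;U)\to 0$, and Proposition~\ref{p:zero} applies.
\end{proof}

For part (ii) we work on $\mathbb T^2=\R^2/\mathbb Z^2$. Let $\mathcal P$ be the class of weak solutions on $\mathbb T^2$ which are affine on each cell of some finite polygonal decomposition.
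For $w\in\mathcal P$, let $J_w$ be the jump set of $\nabla w$, and let
\begin{align*}
E_p(w)=\int_{J_w}|\nabla w^+-\nabla w^-|^p\,d\Ha\,.
\end{align*}
Ambrosio, De Lellis and Mantegazza \cite{ADM99} showed by a microstructure that this line energy is not lower semicontinuous for $p>3$.
We drive it all the way to zero, by letting the angle of each jump perform a random walk with small steps.

\begin{proof}[Proof of Theorem~\ref{t:c0}(ii)]
It is enough to consider $3<p\leq 4$, and the constants below are uniform in this range.
Up to finitely many points, $J_w$ is a finite disjoint union of \emph{walls}.
A wall is an open segment near which, in orthonormal coordinates where it lies on the $x_1$-axis,
\begin{align}\label{eq:wall}
\pm w=b+x_1\cos\theta+|x_2|\sin\theta\qquad\text{for some }\theta\in(0,\pi)\,.
\end{align}
We describe the construction for the sign $+$. For the other sign it is applied to $-w$.
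Given $\eta\in(0,1)$, a wall is \emph{active} if $\eta\leq\theta\leq\pi-\eta$.

\medskip
\noindent\emph{Step 1. The elementary perturbation.}

Let $e(\theta)=(\cos\theta,\sin\theta)$. For an active wall, set $q_\pm=e(\theta\pm\eta)-e(\theta)$. Given $\lambda>0$, define
\begin{align*}
\psi(x)=\Big(\min\big\lbrace q_-\cdot x\,,\ q_+\cdot(x-(\lambda,0))\big\rbrace\Big)_+\qquad\text{for }x_2\geq 0\,,
\end{align*}
and extend $\psi$ evenly in $x_2$.
The vector $q_\pm$ is orthogonal to $e(\theta\pm\eta/2)$. So the support of $\psi$ in the upper half-plane is the triangle with base $[0,\lambda]\times\lbrace 0\rbrace$ whose other sides have directions $e(\theta-\eta/2)$ and $e(\theta+\eta/2)$.
Its angle at the apex is $\eta$, and its sides have length at most $2\lambda/\eta$.

Adding $\psi$ to the right-hand side of \eqref{eq:wall} gives a piecewise affine solution of \eqref{eq:eik}.
Off the axis, the new jumps lie on six segments of length at most $2\lambda/\eta$, and they have size at most $2\eta$. Thus
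\begin{align}\label{eq:bump}
|\nabla\psi|\leq\eta\,,\qquad|D\nabla\psi|(\R^2)\lesssim\lambda\,,
\end{align}
and the new jumps off the axis contribute $\lesssim\lambda\eta^{p-1}$ to $E_p$.

On the base, the angle $\theta$ is replaced by $\theta'\in\lbrace\theta-\eta,\theta+\eta\rbrace$.
Since $\psi$ vanishes at both ends of the base, the mean of $\cos\theta'$ there is $\cos\theta$.
Averaging the identity $\cos\theta\cos\theta'+\sin\theta\sin\theta'=\cos\eta$ gives
\begin{align}\label{eq:drop}
\fint_0^\lambda\sin\theta'\,dx_1=\sin\theta-\frac{1-\cos\eta}{\sin\theta}\leq\sin\theta-\frac{\eta^2}4\,.
\end{align}

\medskip
\noindent\emph{Step 2. Dissolving one wall.}

Let $I$ be a wall of length $|I|\leq\eta$. We modify $w$ near $I$ by successive \emph{moves}.
At each time, $I$ consists, up to finitely many points, of finitely many walls and of intervals without jump, on which we set $\sin\theta=0$.
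A move divides the middle half of each active wall in $I$ into $N$ equal bases, and adds the corresponding translates of $\psi$.
For all large $N$, their supports have disjoint interiors and lie in the regions where \eqref{eq:wall} holds.
The result is then in $\mathcal P$, and the jumps already present off $I$ are unchanged.

Let $a$ be the total length of the active walls in $I$ before a move.
By \eqref{eq:drop}, the move decreases $\int_I\sin\theta\,d\Ha$ by at least $a\eta^2/8$. It creates jumps off $I$ of cost $\lesssim a\eta^{p-1}$.
We repeat moves until $a\leq\eta|I|$.
This takes finitely many moves, and the sum of the corresponding lengths $a$ is at most $8|I|/\eta^2$.
So the jumps created off $I$ have total cost $\lesssim\eta^{p-3}|I|$.

The cost carried by $I$ itself is at most $16|I|$ at all times. At the end it is $\lesssim\eta|I|$, because inactive walls have jumps of size at most $2\eta$.
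Finally, by \eqref{eq:bump}, the change $f$ in the gradient during one move satisfies
\begin{align}\label{eq:move}
\int_{\mathbb T^2}|D^hf|^p\,dx\lesssim\eta^{p-1}|h|\qquad\text{for all }h\,,
\end{align}
and $\|f\|_{L^4}$ can be made arbitrarily small by taking $N$ large.

\medskip
\noindent\emph{Step 3. Iteration.}

We start from $\dist(x_2,\mathbb Z)$ and proceed in stages.
At the beginning of stage $k$, let $\Lambda_k$ be the length of the jump set. Choose $\eta=\eta_k\in(0,1)$ such that $\eta_k^{1/k}(1+\Lambda_k)\leq 1/k$.
Cut the jump set into finitely many walls of length at most $\eta_k$, and apply Step~2 to them one after another.

Throughout the stage, $E_p$ exceeds its initial value by at most $16\eta_k+C\eta_k^{p-3}\Lambda_k$. At the end of the stage, $E_p\lesssim\eta_k^{p-3}\Lambda_k$.
Let $w_1,w_2,\ldots$ be the functions obtained after the successive moves, over all stages, and let $f_j=\nabla w_{j+1}-\nabla w_j$.
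For every $p\in(3,4]$, these bounds and \eqref{eq:move} give
\begin{align}\label{eq:tozero}
E_p(w_j)\to 0\,,\qquad\sup_{h\neq 0}\frac 1{|h|}\int_{\mathbb T^2}|D^hf_j|^p\,dx\to 0\,.
\end{align}

It remains to fix the integer $N$ in each move.
The set of points $x$ for which $[x,x+h]$ meets two edges of $w_j$ has measure $O(|h|^2)$.
So, once $w_j$ is constructed, we can choose $0<h_j<\min(h_{j-1},1/j)$, with $h_0=1$, such that
\begin{align*}
\int_{\mathbb T^2}|D^h\nabla w_j|^p\,dx\leq\Big(E_p(w_j)+\frac 1j\Big)|h|\qquad\text{for }|h|\leq h_j,\ 3<p\leq 4\,.
\end{align*}
We then take $N$ so large in the next move that $\|f_j\|_{L^4}\leq 2^{-j}h_j$.

The gradients $\nabla w_j$ converge in $L^4$ to the gradient of a weak solution $u$ on $\mathbb T^2$.
For $h_{j+1}<|h|\leq h_j$, we write $\nabla u=\nabla w_j+f_j+\sum_{i>j}f_i$ and obtain
\begin{align*}
\|D^h\nabla u\|_{L^p}\leq\Big(E_p(w_j)+\frac 1j\Big)^{1/p}|h|^{1/p}+\|D^hf_j\|_{L^p}+2|h|\,.
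\end{align*}
By \eqref{eq:tozero}, the right-hand side is $o(|h|^{1/p})$ as $h\to 0$. This is \eqref{eq:c0}.
\end{proof}

\end{document}
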